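\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GW}{\operatorname{GW}}

\begin{document}

\title{Vanishing symplectic homology and projective duality}
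\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complement $W$ of a smooth hyperplane section $\Sigma$ of a projective manifold $X$ is subcritical exactly when the dual variety of $X$ is not a hypersurface, and that this is also exactly when the compact subsets of $W$ are displaceable. This gives the converse of a theorem of Biran and Jerby, and makes the dual defect of $X$ a symplectic invariant of $W$. If $X$ has odd dimension, no other hyperplane complement has vanishing symplectic homology.

The proof rests on a criterion that holds for every Liouville domain with Boothby--Wang boundary, over every field and without monotonicity. Symplectic homology vanishes if and only if the spheres of degree one through a point of $X$ sweep out a non-zero class in $H_*(X,\Sigma)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

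In this paper we decide which complements of smooth hyperplane sections are subcritical, and which have vanishing symplectic homology. Our starting point is the work of Diogo and Lisi \cite{DLa,DLb}. When a symplectic manifold and a divisor in it are both monotone, they express the symplectic homology differential of the complement through Gromov--Witten invariants. We ask whether the resulting homology is zero, with no monotonicity assumption. The answer is given by classical projective geometry.

The question goes back to the subcritical polarizations of Biran and Cieliebak \cite{BC01}; see also \cite{Bir02}. Their conjecture that these have degree one was proved by Geiges, Sporbeck and Zehmisch \cite{GSZ21}. Biran and Jerby \cite{BJ13} showed that manifolds with small dual variety give examples. In the monotone case, subcriticality and the vanishing of symplectic homology are tied to an invertible class in the quantum cohomology of the divisor \cite{BJ13,BKK24}, and Jo and Kang \cite{JK26} prove rigidity of the skeleton when the degree exceeds one. See \cite{GP20,GP21} for the role of Gromov--Witten invariants in more general divisor complements, and \cite{Zho26} for related uses of Rabinowitz Floer homology.

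Throughout, $X\subset \CP^N$ denotes a connected projective manifold of complex dimension $n\ge1$ whenever we speak of hyperplane sections. Its \emph{dual variety} $X^\vee$ is the set of hyperplanes tangent to $X$, and its \emph{dual defect} is
\[
\df(X)=N-1-\dim X^\vee ,
\]
with $\dim\emptyset=-1$. For a smooth ample divisor $\Sigma\subset X$, we write $W$ for the Liouville completion of $X\setminus\Sigma$. We call $W$ \emph{$j$-subcritical} if it is isomorphic to a finite type Weinstein manifold whose critical points have index at most $n-j$, and \emph{subcritical} if it is $1$-subcritical. Symplectic homology is graded cohomologically and written $SH^*(W;\K)$. It includes all free homotopy classes of orbits, and $\K$ is any field.

We prove three main results. The first is the classification.

\begin{theorem}\label{T:main}
Let $\Sigma$ be a smooth hyperplane section of $X\subset\CP^N$. The following are equivalent:
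\begin{enumerate}[(i)]
\item the dual variety of $X$ is not a hypersurface, i.e.\ $\df(X)>0$;
\item $W$ is subcritical;
\item every compact subset of $W$ can be displaced by a Hamiltonian isotopy;
\item $SH^*(W;\Q)=0$, and the intersection form on $H_n(W;\Q)$ is zero.
\end{enumerate}
If $n$ is odd, they are also equivalent to:
\begin{enumerate}
\item[(v)] $SH^*(W;\K)=0$ for some field $\K$.
\end{enumerate}
For every $n$, the dual defect is the largest $j\ge0$ such that $W$ is $j$-subcritical.
\end{theorem}

The implication (i)$\Rightarrow$(ii) is the theorem of Biran and Jerby, and (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are standard. Our contribution is the way back from (iv) and (v) to (i). For odd $n$, the weaker implication (ii)$\Rightarrow$(i) is classical, because a vanishing cycle then has non-zero self-intersection (compare \cite{LS86}). That argument is not available for even $n$, and it says nothing about (iii) or (v).

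In even dimensions there are further complements with vanishing symplectic homology. The second result detects all of them, and allows any smooth ample divisor. Call a rational curve $\ell\subset X$ a \emph{line} if $\ell\cdot\Sigma=1$. The lines through a general point sweep out a cycle. Let $C=\sum_j C_j\in H^*(X;\Z)$ be its Poincar\'e dual, split by degree, and let $h$ be the Poincar\'e dual of $\Sigma$.

\begin{theorem}\label{T:ample}
Let $\Sigma$ be a smooth ample divisor in a connected projective manifold $X$ of dimension $n$. Then $SH^*(W;\K)=0$ if and only if
\[
C_j\notin h\cup H^{j-2}(X;\K)\qquad\text{for some } j\le n .
\]
If $\Sigma$ is a hyperplane section, this can only happen for $j=n-\df(X)$. If it happens and $\df(X)=0$, then $n$ is even and $H^n(W;\K)$ is one-dimensional.
\end{theorem}

Both theorems build on the third, which is purely symplectic. Let $\overline W$ be a Liouville domain whose boundary is a prequantization space. Collapsing the Reeb orbits gives a closed symplectic manifold $X$ with a divisor $\Sigma$, and the class $C$ is defined by holomorphic spheres that have intersection number $1$ with $\Sigma$ (Definition \ref{D:C}).

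\begin{theorem}\label{T:criterion}
Let $\overline W$ be a connected Liouville domain whose Reeb flow on the boundary is a free circle action. Then $SH^*(W;\K)=0$ if and only if $C|_W\ne0$ in $H^*(W;\K)$.
\end{theorem}

Section \ref{S:setup} fixes the geometric set-up. In Section \ref{S:complex} we describe $SH^*(W;\K)$ by the Floer theory of $X$ in short action windows, where classical transversality suffices. The idea of working in $X$ comes from \cite{BSV22,PS24}. In Section \ref{S:t} we study multiplication by a class $t$ associated with $\Sigma$. This is a version of the Borman--Sheridan class, whose periodicity properties appear in \cite{Ueb19,GP20}; we derive what we need from Seidel's change of variables \cite{Sei97}. Section \ref{S:vanishing} proves Theorem \ref{T:criterion}. Section \ref{S:duality} deduces the other two theorems from the fact that all lines through a point lie in each hyperplane tangent at that point. We end with examples in Section \ref{S:examples}.

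\section{Set--up}\label{S:setup}

Let $(\overline W,\lambda)$ be a connected Liouville domain of dimension $2n$, with boundary $Y$ and completion $W$. Assume that the Reeb flow on $Y$ is a free circle action, and rescale $\lambda$ so that its period is $1$. Collapsing the orbits produces a closed symplectic manifold $(X,\omega)$ containing $\Sigma=Y/S^1$ as a symplectic submanifold of codimension $2$ \cite[Section 2]{DLa}. Conversely, every symplectic divisor dual to a positive multiple of $[\omega]$ arises in this way, up to scaling \cite[Lemma 2.2]{DLb}. For a smooth ample divisor this is Biran's decomposition \cite{Bir01}, and $W$ is then the usual completion of the affine variety $X\setminus\Sigma$. As manifolds, we identify $W$ with $X\setminus \Sigma$.

The Liouville flow embeds $(-\infty,0]\times Y$ in $\overline W$. Define $\rho\colon X\to[0,1]$ to be $e^r$ on the image of $\{r\}\times Y$, and $0$ on the remaining set, which is the skeleton. The function $\rho$ is continuous, it is smooth on $\{\rho>0\}$, and $\Sigma=\{\rho=1\}$. With the convention $\omega(\cdot,X_H)=dH$, it generates a circle action $\psi$ on $\{\rho>0\}$ that fixes $\Sigma$ and is free elsewhere.

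If $u$ maps a compact oriented surface $P$ to $X$, and $u(\partial P)$ misses $\Sigma$, then Stokes' theorem gives
\begin{equation}\label{E:stokes}
\int_P u^*\omega=\int_{\partial P}u^*\lambda+u\cdot\Sigma .
\end{equation}
In particular, the area of a sphere is the integer $u\cdot \Sigma$, which we call its \emph{degree}. Holomorphic spheres of degree one have minimal area. They are therefore simple, and they form a compact moduli space modulo reparametrization.

\begin{definition}\label{D:C}
Choose a generic compatible almost complex structure $J$ and a generic point $x\in X$. Let $\M_x$ be the space of $J$-holomorphic spheres $u$ of degree one with $u(0)=x$, modulo the automorphisms of $(\CP^1,0)$. It is a closed oriented manifold, of dimension $2c_1(A)-4$ in the class $A$. Let $\U_x\to\M_x$ be the universal $\CP^1$-bundle. We define $C\in H^{\mathrm{even}}(X;\Z)$ to be Poincar\'e dual to the image of $[\U_x]$ under evaluation.
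\end{definition}

The usual cobordism argument shows that $C$ is independent of the choices. It also shows that any $J$ and $x$ for which $\M_x$ is cut out transversally may be used.

From now on, cohomology has coefficients in $\K$ unless stated otherwise. The same spheres, with two free marked points, define a map $\gamma\colon H^*(X)\to H^*(X)$ by
\[
\int_X\gamma(a)\cup b=\sum_{A\cdot\Sigma=1}\GW_A(a,b).
\]
Let $h$ be the Poincar\'e dual of $\Sigma$, and weight a sphere of degree $k$ by $q^k$ in the quantum product. By the divisor axiom,
\begin{equation}\label{E:quantum}
h\star a=h\cup a+q\,\gamma(a)\pmod{q^2}.
\end{equation}
For $\alpha\in H^*_c(W)$, write $\bar\alpha\in H^*(X)$ for its extension by zero. Taking $b$ to be the class of a point, we see that the degree $0$ component of $\gamma(\bar\alpha)$ is
\begin{equation}\label{E:pairing}
\gamma(\bar\alpha)_0=\int_W\alpha\cup C|_W\ \in\ \K .
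\end{equation}
By Poincar\'e duality, this is non-zero for some $\alpha$ exactly when $C|_W\neq0$.

\section{The chain complex}\label{S:complex}

\subsection{Action windows}

A \emph{window} is an interval $I=(a,b]$ with $b-a<2$. Let $H\colon S^1\times X\to\R$ be non-degenerate. A \emph{generator} is a pair $(x,c)$, where $x$ is a contractible $1$-periodic orbit and the \emph{action} $c$ is a real number with
\[
c\equiv\int_{S^1}H(\theta,x(\theta))\,d\theta-\int_{D^2} u^*\omega \pmod \Z
\]
for a disk $u$ bounding $x$. Let $CF^I(H)$ be the $\Z/2$-graded vector space spanned by the generators with action in $I$. The coefficient of $(x',c')$ in the differential of $(x,c)$ counts the rigid Floer cylinders of energy $c'-c$ that converge to $x$ at $+\infty$ and to $x'$ at $-\infty$. Continuation maps and products are defined in the same way, by prescribing the topological energy. Signs come from the usual orientation lines.

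Every curve that enters these definitions, or the proofs of the properties below, has energy less than $2$. A limit of such curves contains at most one non-constant sphere, and that sphere is simple. For generic domain-dependent almost complex structures, configurations with one simple bubble are transverse, and hence have codimension $2$. (Vary $J$ at the domain point where the bubble is attached, near an injective point of the bubble away from the node.) In the classical constructions \cite{HS95,PSS96}, \cite[Chapter 12]{MS12}, semipositivity serves only to control multiply covered bubbles. Those constructions thus apply here, for every $X$ and every $\K$.

For continuous $H\colon X\to\R$, define $HF^I(H)$ as the direct limit of $HF^I(H')$ over non-degenerate $H'<H$. We use the following standard properties, for Hamiltonians that are functions of $\rho$.

\begin{enumerate}[(F1)]
\item If $H\le H'$, $a'\le a$ and $b'\le b$, there is a \emph{natural map} $HF^{(a,b]}(H)\to HF^{(a',b']}(H')$. Natural maps compose to natural maps. For $a<b<c$ there is a natural long exact sequence
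\[
\cdots\to HF^{(b,c]}(H)\to HF^{(a,c]}(H)\to HF^{(a,b]}(H)\to\cdots .
\]
There are natural isomorphisms $HF^I(H)\cong HF^{I+c}(H+c)$ for $c\in\R$, and $q\colon HF^I(H)\to HF^{I+1}(H)$.

\item There is an associative product
\[
HF^{(a,b]}(H)\otimes HF^{(a',b']}(H')\to HF^{(a+a',c]}(H+H'),
\]
where $c=\min(a+b',a'+b)$. It commutes with the maps in (F1). In particular, multiplication by a fixed even class with window length $l$ is a morphism of long exact sequences, for windows of length at most $l$.

\item If the endpoints of $I$ are not integers, then $HF^I(0)=\bigoplus_{r\in I\cap\Z}q^rH^*(X)$. The natural maps between these groups are inclusions and projections, the connecting maps vanish, and the product is the quantum product. Multiplication by the class $1$ is the natural map.

\item If $H$ is smooth and sufficiently $C^2$-small, and $a<b$ are regular values in $[-\frac12,\frac12]$, then $HF^{(a,b]}(H)=H^*(\{H\le b\},\{H\le a\})$. This is compatible with the long exact sequences and with (F3); see \cite{SZ92,HS95}.
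\end{enumerate}

\subsection{Multiples of $\rho$}

For small $\delta>0$, let $f=f_\delta$ be a smooth convex function of $\rho$ that equals $\delta$ for $\rho\le\delta/2$ and equals $\rho$ for $\rho\ge2\delta$. Then $f$ is smooth on $X$, and $|f-\rho|\le\delta$.

Let $s\notin\Z$. The $1$-periodic orbits of $sf$ are the points of $\Sigma$, with actions in $s+\Z$, and orbits in $\{\rho\le2\delta\}$. The latter are constant or cover circles of $\psi$. By \eqref{E:stokes}, their actions lie in $s(f-\rho f')+\Z$, which is within $|s|\delta$ of $\Z$. If $s\in\Z$, all actions are within $|s|\delta$ of $\Z$. We therefore set
\[
\Spec(s)=\Z\cup(s+\Z).
\]

\begin{lemma}\label{L:stable}
Let $s\le s'$, $a'\le a$ and $b'\le b$. Suppose that $[a',a]$ and $[b',b]$ are disjoint from $\Spec(s'')$ for all $s''\in[s,s']$. Then the natural map
\[
HF^{(a,b]}(s\rho)\to HF^{(a',b']}(s'\rho)
\]
is an isomorphism. These groups are also computed by small non-degenerate perturbations of $sf_\delta$, for $\delta$ small.
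\end{lemma}

\begin{proof}
If the closure of a window misses $\Spec(s)$, then the Floer group of $s\rho$ in that window is zero. Indeed, a cofinal family of perturbations of the functions $sf_\delta-\text{const}$ has no generators there. The long exact sequence now gives the case $s=s'$.

If $s'-s=\nu$ is small, then the inequalities $s\rho\le s'\rho\le s\rho+\nu\le s'\rho+\nu$ give three consecutive natural maps. The composite of any two consecutive ones is an isomorphism, by the first case. Hence all three are isomorphisms. The general case follows by subdividing $[s,s']$. The same interleaving argument proves the last sentence.
\end{proof}

We will identify groups related by Lemma \ref{L:stable}. For $k\in\Z$ and $s\notin\Z$, define
\[
G_k=HF^{(-\frac12,\frac12]}(k\rho),\qquad
B_k=HF^{(-\frac18,\frac18]}\big((k+\tfrac12)\rho\big),\qquad
S(s)=HF^{(s-\eta,s+\eta]}(s\rho),
\]
where $\eta>0$ is small. The group $G_k$ can also be computed at the slopes $k\pm\frac14$. The group $B_k$ can be computed at any slope $s\in(k,k+1)$, in any window whose closure meets $\Spec(s)$ only in the interior point $0$. The group $S(s)$ is generated by orbits near $\Sigma$, and up to natural isomorphism it depends only on $\lfloor s\rfloor$.

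Cut the window $(-\frac12,\frac12]$ at $-\frac18$ for the slope $k-\frac14$, and at $\frac18$ for the slope $k+\frac14$. After shifting the groups $S$ by $q^{-k}$, we obtain two exact triangles
\begin{equation}\label{E:triangles}
B_{k-1}\to G_k\to S(k-\tfrac14)\xrightarrow{[1]},
\qquad\quad
S(k+\tfrac14)\to G_k\to B_k\xrightarrow{[1]}.
\end{equation}
The composites $B_{k-1}\to G_k\to B_k$ and $G_k\to B_k\to G_{k+1}$ are natural maps. To see this for the second one, compute $B_k$ and $G_{k+1}$ in the window $(-\frac12,\frac18]$, at slopes $k+\frac14$ and $k+\frac34$. Thus $\varinjlim G_k=\varinjlim B_k$.

For $k=0$, Lemma \ref{L:stable} lets us pass to arbitrarily small slopes. By (F4), the triangles \eqref{E:triangles} then become the usual ones
\begin{equation}\label{E:zero}
H^*_c(W)\to H^*(X)\to H^*(\Sigma)\xrightarrow{[1]},
\qquad
H^{*-2}(\Sigma)\to H^*(X)\to H^*(W)\xrightarrow{[1]}.
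\end{equation}
In particular $B_{-1}=H^*_c(W)$, $G_0=H^*(X)$ and $B_0=H^*(W)$.

\subsection{Comparison with symplectic homology}

\begin{proposition}\label{P:SH}
There is an isomorphism $\varinjlim B_k\cong SH^*(W;\K)$.
\end{proposition}

\begin{proof}
Choose small numbers $\epsilon_k>0$ with $\epsilon_{k+1}\le\epsilon_k/2$. Choose non-degenerate Hamiltonians $H_k$ with
\[
(k+\tfrac12)\rho-2\epsilon_k<H_k<(k+\tfrac12)\rho-\epsilon_k ,
\]
obtained from $(k+\frac12)f_{\delta_k}-\frac32\epsilon_k$ by a small perturbation supported away from the shell $\{\frac14\le\rho\le\frac34\}$. They increase with $k$, and they compute the direct system $B_k$.

The orbits near $\Sigma$ have actions close to $\frac12+\Z$. Each remaining orbit $x$ lies in $\{\rho<\frac14\}$ and gives exactly one generator in the window $(-\frac18,\frac18]$, of action $\int H_k\,d\theta-\int x^*\lambda$. These are also the generators for the Hamiltonian on $W$ that agrees with $H_k$ on $\{\rho\le\frac12\}$ and is linear elsewhere. By \eqref{E:stokes}, each cylinder $u$ counted by the differential or by a continuation map has $u\cdot\Sigma=0$.

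We claim that these cylinders stay in $\{\rho<\frac12\}$, by the integrated maximum principle \cite[Lemma 7.2]{AS10}. Take $J$ of contact type on the shell, and interpolate linearly between consecutive Hamiltonians. Write $(\tau,\theta)$ for the coordinates on the cylinder. After subtracting a function of $\tau$, we have $H=a(\tau)\rho$ on the shell and $\partial_\tau H\le0$ on $\{\rho\ge\frac14\}$. Let $r\in(\frac14,\frac12)$ be a regular value of $\rho\circ u$, and let $P=u^{-1}\{\rho\ge r\}$. Then
\[
E(u|_P)\le\int_P \big(u^*\omega-d(H(u)\,d\theta)\big)
=u\cdot\Sigma+\int_{\partial P}\lambda(du-X_H\otimes d\theta)\le 0 ,
\]
where the last step uses the contact type condition. So $du=X_H\otimes d\theta$ on $P$. Since $r$ is a regular value, $P$ is empty.

The same argument confines the corresponding cylinders in $W$. The two direct systems therefore count the same solutions, with the same signs.
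\end{proof}

\section{Multiplication by the divisor}\label{S:t}

\subsection{Statement of the main proposition}

Fix $0<\epsilon<\frac1{16}$. A class in $G_1$ can be regarded as a class in $HF^{(-\epsilon,1-\epsilon]}(\rho)$. By (F2) and Lemma \ref{L:stable}, multiplication by an even class in $G_1$ maps each triangle in \eqref{E:triangles} to the corresponding triangle for $k+1$.

\begin{proposition}\label{P:t}
There is an even class $t\in G_1$ with the following properties.
\begin{enumerate}[(a)]
\item The map $t\colon B_{-1}\to B_0$ sends $\alpha\in H^*_c(W)$ to $\gamma(\bar\alpha)|_W\in H^*(W)$.
\item The map $t\colon S(s)\to S(s+1)$ is an isomorphism for every $s\in\Z\pm\frac14$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition, in the following steps:
\begin{itemize}
\item Section \ref{S:construct} constructs $t$ and proves (a), using only (F1)--(F4).
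\item Section \ref{S:local} shows that the groups $S(s)$ and their products are local near $\Sigma$, and uses the circle action to shift slopes by $1$.
\item Section \ref{S:proof} deduces (b).
\end{itemize}

\subsection{The class $t$}\label{S:construct}

Consider $h$ as a class in $HF^{(-\epsilon,\frac32]}(0)\cong HF^{(-\epsilon,\frac32]}(\frac14\rho)$. Its image in $HF^{(-\epsilon,\frac18]}(\frac14\rho)=H^*(W)$ is zero. Hence $h$ is the image of an even class
\[
\sigma_0\in HF^{(\frac18,\frac32]}(\tfrac14\rho).
\]
The image of $\sigma_0$ in $S(\frac14)=H^{*-2}(\Sigma)$ maps to $h\in G_0$, and so does the Thom class $1\in H^0(\Sigma)$. By \eqref{E:zero}, their difference comes from $H^*(W)$ under the connecting map. We subtract from $\sigma_0$ the image of that class of $H^*(W)$ under the connecting map into $HF^{(\frac18,\frac32]}(\frac14\rho)$. Now $\sigma_0$ maps to the Thom class in $S(\frac14)$, and it still maps to $h$.

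Let $\sigma$ be the image of $\sigma_0$ in
\[
HF^{(\frac18,\frac32]}(\rho)\cong HF^{(1-\epsilon,\frac32]}(\rho)\cong HF^{(\frac12,\frac32]}(\rho),
\]
and put $t=q^{-1}\sigma\in G_1$. By construction, $\sigma$ and $h\in HF^{(-\epsilon,\frac32]}(0)$ have the same image in $HF^{(-\epsilon,\frac32]}(\rho)$.

\begin{proof}[Proof of Proposition \ref{P:t}(a)]
Let $\alpha\in B_{-1}=HF^{(-\frac18,\frac12]}(-\frac14\rho)$. The natural map $HF^{(\frac12,\frac32]}(-\frac14\rho)\to HF^{(\frac12,\frac32]}(0)$ is an isomorphism, and connecting maps vanish at slope $0$. So $\alpha$ lifts to a class $\tilde\alpha\in HF^{(-\frac18,\frac32]}(-\frac14\rho)$. The image of $\tilde\alpha$ at slope $0$ is $\bar\alpha+qa_1$, for some $a_1\in H^*(X)$.

Consider the windows
\[
I'=(\tfrac78-\epsilon,\tfrac{11}8],\qquad I=(-\tfrac18-\epsilon,\tfrac{11}8].
\]
We have $HF^{I'}(\frac34\rho)=qB_0$, and the product $\sigma\cdot\tilde\alpha$ in this group is $q\,(t\cdot\alpha)$. Let $\iota\colon HF^{I'}(\frac34\rho)\to HF^{I}(\frac34\rho)$ be the natural map. By naturality of the product, $\iota(\sigma\cdot\tilde\alpha)$ is the image of
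\[
h\star(\bar\alpha+qa_1)=q\big(\gamma(\bar\alpha)+h\cup a_1\big)\in HF^I(0).
\]
Here we used \eqref{E:quantum} and $h\cup\bar\alpha=0$. The natural map $HF^{I'}(0)\to HF^{I'}(\frac34\rho)$ is restriction from $X$ to $W$, and $h|_W=0$. Hence
\[
\iota\big(q\,(t\cdot\alpha)\big)=\iota\big(q\,\gamma(\bar\alpha)|_W\big).
\]

It remains to see that $\iota$ is injective. Its kernel is the image of the connecting map from $HF^{I\setminus I'}(\frac34\rho)$. By Lemma \ref{L:stable}, every class in that group comes from slope $0$, where the connecting map vanishes.
\end{proof}

\subsection{Floer solutions near $\Sigma$}\label{S:local}

Let $U=\{\rho>\frac12\}$. Fix a compatible almost complex structure $J_0$ on $X$ that is $\psi$-invariant on $U$. Fix $f=f_\delta$, with $\delta$ small enough for the finitely many slopes under discussion.

Let $P$ be a cylinder or a pair of pants. Let $\beta$ be a closed $1$-form on $P$ that equals $s_i\,d\theta$ on the $i$-th cylindrical end, where $s_i\notin\Z$. We consider the equation
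\begin{equation}\label{E:floer}
(du-X_f\otimes\beta-X_\kappa)^{0,1}_J=0 .
\end{equation}
Here $\kappa$ is a $1$-form on $P$ with values in $C^\infty(X)$, and $J$ depends on the point of $P$. Both are translation invariant outside a fixed compact subset of $P$. We call $(\kappa,J)$ \emph{small} if it is uniformly $C^\infty$-close to $(0,J_0)$.

Equations of this form, with small generic data, compute the following:
\begin{itemize}
\item the groups $S(s)$;
\item the natural isomorphisms $S(s)\cong S(s')$, for $s'$ close to $s$;
\item the products $S(s_1)\otimes S(s_2)\to S(s_1+s_2)$, for $s_1+s_2\notin\Z$.
\end{itemize}
The products are obtained from (F2) with input windows $(s_i-\eta,s_i+3\eta]$.

\begin{lemma}\label{L:confine}
Let $U'\subset U$ be a neighbourhood of $\Sigma$, and let $\epsilon'>0$. There is $\eta>0$ such that the following holds for all sufficiently small $(\kappa,J)$. If a solution of \eqref{E:floer} has energy at most $\eta$ and an asymptotic orbit in $U$, then its image lies in $U'$. Moreover, it maps each circle $\{\tau\}\times S^1$ of the cylinder, or of an end of $P$, to a loop of diameter less than $\epsilon'$.
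\end{lemma}

\begin{proof}
Take a sequence of such solutions with energies tending to $0$ and data tending to $(0,J_0)$. No sphere can bubble off, so the derivatives are uniformly bounded. Near any sequence of points of $P$, a subsequence therefore converges in $C^\infty_{\mathrm{loc}}$ to a solution of $du=X_f\otimes\beta$, on $P$ or on a cylinder.

Along such a limit $f$ is constant, and each circle in an end is a $1$-periodic orbit of $s_if$. Since $s_i\notin\Z$, the limit is either a constant in $\Sigma$ or has image in $\{\rho\le2\delta\}$. So, far enough along the sequence, each circle in the ends, as well as the complement of the ends, is mapped either close to a single point of $\Sigma$ or into $\{\rho<3\delta\}$. The first alternative holds on one end. By connectedness it holds everywhere.
\end{proof}

By Lemma \ref{L:stable}, we may use windows as short as we like. Only the solutions described in Lemma \ref{L:confine} are then counted. This has two consequences.

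First, the groups $S(s)$ and the operations above split as direct sums over the components of $\Sigma$.

Second, $S(s)$ has a $\Z$-grading. Each generator is a short loop, and we take its Conley--Zehnder index with respect to a small disk, normalized to be the Morse index for small Hamiltonians. A cylinder made of short loops, capped by small disks, is null-homotopic. So the differential has degree $1$, and the natural isomorphisms $S(s)\cong S(s')$ have degree $0$. For $-1<s<0$ we get $S(s)=H^*(\Sigma)$, and for $0<s<1$ we get $S(s)=H^{*-2}(\Sigma)$, both with their usual gradings.

\begin{lemma}\label{L:twist}
Let $s\in\Z\pm\frac14$. There are isomorphisms
\[
\Phi\colon S(1-\epsilon)\to S(-\epsilon),\qquad \Phi'\colon S(s+1-\epsilon)\to S(s-\epsilon)
\]
such that $\Phi'(a\cdot b)=\Phi(a)\cdot b$ for all $a\in S(1-\epsilon)$ and $b\in S(s)$. The map $\Phi$ respects the splitting by components of $\Sigma$, and shifts the degree by a constant on each.
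\end{lemma}

\begin{proof}
We use the change of variables of \cite{Sei97}. Let $P$ be the pair of pants, with $\beta$ and small generic $(\kappa,J)$ defining the product $S(1-\epsilon)\otimes S(s)\to S(s+1-\epsilon)$. Choose $g\colon P\to\R/\Z$ that equals $\theta$ on the first input end and on the output end, and equals $0$ on the second input end.

For $u\colon P\to U$, put $\tilde u(z)=\psi_{-g(z)}(u(z))$. On $U$ the function $f=\rho$ generates $\psi$. So $u$ solves \eqref{E:floer} if and only if $\tilde u$ solves the same equation with data
\[
\tilde\beta=\beta-dg,\qquad\tilde\kappa=\kappa\circ\psi_g,\qquad\tilde J=\psi_g^*J .
\]
The form $\tilde\beta$ has slopes $-\epsilon$ and $s$ on the inputs, and $s-\epsilon$ on the output. The pair $(\tilde\kappa,\tilde J)$ is small on $U$, because $J_0$ is $\psi$-invariant. Extend it from a smaller invariant neighbourhood $U'$ of $\Sigma$ to small generic data on $X$.

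By Lemma \ref{L:confine}, all solutions counted for either set of data lie in $U'$. Hence $u\mapsto\tilde u$ is a bijection between them. The corresponding substitution on the ends gives bijections between generators, and between Floer cylinders. It is the identity on the second input. The maps $d\psi_{-g}$ identify the pulled back Hermitian bundles and the linearized operators. Orientation lines and their gluing isomorphisms depend only on these, so regularity and signs are preserved. We obtain chain isomorphisms that intertwine the two products.

Finally, the substitution changes the Conley--Zehnder index of an orbit near $p\in\Sigma$ by twice the Maslov index of the loop $d\psi_{-\theta}(p)$. This is locally constant in $p$.
\end{proof}

\subsection{Proof of Proposition \ref{P:t}(b)}\label{S:proof}

Let $\bar\sigma\in S(1-\epsilon)$ be the image of the Thom class under $S(\frac14)\cong S(1-\epsilon)$. It is also the class in $S(1-\epsilon)$ obtained by continuing $\sigma_0$ to slope $1-\epsilon$. By naturality, multiplication by $\sigma$ on $S(s)$ is the composite
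\[
S(s)\xrightarrow{\ \bar\sigma\ }S(s+1-\epsilon)\cong S(s+1).
\]
By Lemma \ref{L:twist}, it suffices to show that $\Phi(\bar\sigma)\colon S(s)\to S(s-\epsilon)$ is an isomorphism.

On each component $\Sigma_i$ of $\Sigma$, the class $\bar\sigma$ spans the part of lowest degree. The same is then true of $\Phi(\bar\sigma)\in H^*(\Sigma)$. Thus $\Phi(\bar\sigma)=\sum_i c_i1_{\Sigma_i}$, with every $c_i\neq0$. Since products split over the components, it is enough to consider multiplication by $1_\Sigma\in S(-\epsilon)$.

The class $1_\Sigma$ is the image of the unit under the natural map from the constant Hamiltonian $-\epsilon$ to $-\epsilon\rho$. By (F2) and (F3), multiplication by it is the natural map induced by $s\rho-\epsilon\le(s-\epsilon)\rho$. As in the proof of Lemma \ref{L:stable}, this is inverse to the natural isomorphism $S(s-\epsilon)\to S(s)$. \qed

\section{Spheres of degree one and vanishing}\label{S:vanishing}

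We now prove Theorem \ref{T:criterion}. The main point is that if the unit becomes divisible by $t$ at some slope, then it is already divisible by $t$ in $B_0$.

\begin{lemma}\label{L:descent}
For $k\ge1$, the natural map $B_{k-1}/tB_{k-2}\to B_k/tB_{k-1}$ is injective.
\end{lemma}

\begin{proof}
Consider a morphism $t$ from an exact triangle
\[
A_0\xrightarrow{i}A_0'\xrightarrow{p}A_0''\xrightarrow{\partial}
\]
to another one, $A_1\to A_1'\to A_1''\to$, and suppose that it is bijective on the third terms. We claim that $A_1/tA_0\to A_1'/tA_0'$ is injective.

Suppose $i(x)=ty$. Then $t\,p(y)=p(i(x))=0$, so $p(y)=0$, and $y=i(z)$ for some $z$. Hence $i(x-tz)=0$, so $x-tz=\partial w$ for some $w\in A_1''$. Writing $w=tw'$ gives $x=t(z+\partial w')$, which proves the claim.

By Proposition \ref{P:t}(b), the claim applies to the first triangle in \eqref{E:triangles}, and to the second one after rotating it. So both maps in
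\[
B_{k-1}/tB_{k-2}\to G_k/tG_{k-1}\to B_k/tB_{k-1}
\]
are injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:criterion}]
Suppose that $SH^*(W;\K)=0$. By Proposition \ref{P:SH}, the class $1\in B_0=H^*(W)$ maps to zero in some $B_k$. By Lemma \ref{L:descent}, it is zero in $B_0/tB_{-1}$. By Proposition \ref{P:t}(a), there is $\alpha\in H^*_c(W)$ with $\gamma(\bar\alpha)|_W=1$. Equation \eqref{E:pairing} shows that $C|_W\ne0$.

Conversely, suppose that $C|_W\neq0$. By \eqref{E:pairing}, there is $\alpha\in H_c^*(W)$ with
\[
\gamma(\bar\alpha)=1+\nu,\qquad \nu\in H^{>0}(X).
\]
Since $W$ is connected and non-compact, we also have $\bar\alpha\in H^{>0}(X)$.

By (F2) and (F3), $G=\varinjlim G_k$ is an associative ring with unit, and the natural map $\pi\colon H^*(X)=G_0\to G$ is a unital homomorphism for the cup product. Push the identity of Proposition \ref{P:t}(a) forward along $B_0\to G_1$. This gives $\pi(1+\nu)=t\,\pi(\bar\alpha)$ in $G$. Multiplying on the right by $\pi(y)$, we obtain
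\[
\pi(y)=t\,\pi(\bar\alpha\cup y)-\pi(\nu\cup y)\qquad\text{for all }y\in H^*(X).
\]
Both cup products have higher degree than $y$. Downward induction on the degree gives $\pi=0$. So the unit of $G$ is zero, and $SH^*(W;\K)\cong G=0$.
\end{proof}

\begin{corollary}\label{C:uniruled}
If $SH^*(W;\K)=0$ for some field $\K$, then $X$ has a non-zero Gromov--Witten invariant with a point constraint, in a class $A$ with $A\cdot\Sigma=1$. If $W$ is Weinstein, we may take $c_1(A)\ge n/2+1$.
\end{corollary}

\begin{proof}
Some class $A$ contributes a term of $C$ that is non-zero on $W$. This term has degree $2n+2-2c_1(A)$, and a Weinstein manifold has no cohomology above degree $n$.
\end{proof}

\section{Projective duality}\label{S:duality}

\subsection{Lines through a general point}

Let $\Sigma$ be a smooth ample divisor in a connected projective manifold $X$, and let $J$ be the integrable complex structure. Spheres of degree one are then lines, in the sense of the introduction.

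Every line through a general point $x$ is free \cite[II.3.11]{Kol96}. This means that $u^*TX$ is globally generated, so $H^1(\CP^1,u^*TX(-1))=0$. Hence $\M_x$ is cut out transversally and has its complex orientation. So the class $C$ of Definition \ref{D:C} is dual to the cycle swept out by the lines through $x$.

\begin{lemma}\label{L:lefschetz}
We have $C|_W\ne0$ if and only if $C_j\notin h\cup H^{j-2}(X)$ for some $j\le n$.
\end{lemma}

\begin{proof}
Since $W$ is affine, $H^j(W)=0$ for $j>n$. By \eqref{E:zero}, the kernel of $H^j(X)\to H^j(W)$ is the image of $H^{j-2}(\Sigma)$. If $j\le n$, the Lefschetz hyperplane theorem says that every class in $H^{j-2}(\Sigma)$ is restricted from $X$. The kernel is therefore $h\cup H^{j-2}(X)$.
\end{proof}

From now on, $\Sigma$ is a hyperplane section of $X\subset\CP^N$ and $d=\df(X)$. We use the following result.

\begin{theorem}[Biran--Jerby \cite{BJ13}]\label{T:BJ}
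The manifold $W$ is $d$-subcritical.
\end{theorem}

The underlying computation is that of Andreotti and Frankel. On $X\cap\C^N$, consider the squared distance to a generic point. Its index at a critical point is at most the rank of the second fundamental form in a conormal direction. That rank is at most $n-d$ (see \cite{Tev05}).

\subsection{Specializing to a tangent hyperplane}

\begin{proposition}\label{P:degree}
The class $C|_W$ lies in $H^{n-d}(W)$. If $d=0$ and $C|_W\ne0$, then $C|_W$ spans $H^n(W)$.
\end{proposition}

\begin{proof}
By Theorem \ref{T:BJ}, $H^j(W)=0$ for $j>n-d$. We must show that $C_j|_W=0$ for $j<n-d$. If $X$ is a linear space, then $d=n$ and there is nothing to prove. Assume that it is not.

Consider the pairs $(x,H)$, where $H$ is a hyperplane containing the embedded tangent space of $X$ at $x$. They form an irreducible variety of dimension $N-1$, which maps onto both $X$ and $X^\vee$. Choose a general such pair. Then $H$ does not contain $X$. The singular locus of $\Sigma_0=X\cap H$ is a general fibre of the map to $X^\vee$, so it has dimension $d$.

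Every line in $X$ through $x$ lies in the tangent space at $x$, and hence in $\Sigma_0$. So the homology class dual to $C_j$ comes from $H_m(\Sigma_0)$, where $m=2n-j$. Under the duality $H^j(W)\cong H_m(X,\Sigma)$, the class $C_j|_W$ vanishes exactly when this homology class comes from $H_m(\Sigma)$. It thus suffices to prove that
\begin{equation}\label{E:images}
\operatorname{im}\big(H_m(\Sigma_0)\to H_m(X)\big)\subset\operatorname{im}\big(H_m(\Sigma)\to H_m(X)\big)\qquad\text{for } m>n+d .
\end{equation}

Take the pencil spanned by $\Sigma_0$ and $\Sigma$, over a small disk $D$ centred at $\Sigma_0$. Its other members $\Sigma_z$, $z\in D\setminus\{0\}$, are smooth. They are isotopic to $\Sigma$, since the smooth hyperplane sections form a connected family. The total space $\mathcal X\subset X\times D$ is a hypersurface of dimension $n$ in a complex manifold. So the shifted constant sheaf $\K_{\mathcal X}[n]$ is perverse. Let $\phi$ be the complex of vanishing cycles of $\K_{\mathcal X}$ for the proper map $\mathcal X\to D$. Then $\phi[n-1]$ is perverse, and there is an exact sequence
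\[
\mathbb H^{m-1}(\Sigma_0;\phi)\to H^m(\Sigma_0)\to H^m(\Sigma_z),
\]
compatible with restriction from $X$. See \cite[Chapters 4 and 5]{Dim04} for these facts.

The map $\mathcal X\to D$ is a submersion at the smooth points of $\Sigma_0$. So $\phi$ is supported on the singular locus of $\Sigma_0$, which is compact of dimension $d$. A perverse sheaf on such a space has no hypercohomology above degree $d$. Hence $\mathbb H^{m-1}(\Sigma_0;\phi)=0$ for $m>n+d$. In this range, a class in $H^m(X)$ that vanishes on $\Sigma_z$ also vanishes on $\Sigma_0$. Dualizing gives \eqref{E:images}, and proves the first statement.

Now let $d=0$. We may assume that $\Sigma$ is general, and we take a general pencil through it. This is a Lefschetz pencil, and each singular member $\Sigma_i$ is a section $\Sigma_0$ as above. We use two facts from Lefschetz theory \cite{Lam81}. The thimbles $\Delta_i$ of a system of vanishing paths span $H_n(X,\Sigma)$. Also, the image of $H_n(\Sigma_i)$ in $H_n(X)$ equals that of $H_n(\Sigma\cup\Delta_i)$, because the union of the fibres over the $i$-th path retracts to both spaces.

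The class dual to $C_n$ comes from every $\Sigma_i$. So $C|_W$, seen in $H_n(X,\Sigma)$, is a multiple of $[\Delta_i]$ for every $i$. If it is non-zero, then every $[\Delta_i]$ is a multiple of it, and it spans.
\end{proof}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:ample}}

Theorem \ref{T:ample} follows from Theorem \ref{T:criterion}, Lemma \ref{L:lefschetz} and Proposition \ref{P:degree}, since $C$ has even degree. In particular,
\begin{equation}\label{E:key}
SH^*(W;\K)=0\quad\Longrightarrow\quad 0\ne C|_W\in H^{n-d}(W;\K)\ \text{ and $n-d$ is even.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
(i)$\Rightarrow$(ii) is Theorem \ref{T:BJ}.

(ii)$\Rightarrow$(iii). By Cieliebak's splitting theorem \cite[Chapter 14]{CE12}, $W$ is symplectomorphic to a product $V\times\C$. Compact subsets of such a product are displaceable.

(iii)$\Rightarrow$(iv). A Liouville domain that is displaceable in its completion has vanishing symplectic homology \cite{Rit13,GS18}. Any two compact cycles can be made disjoint by an isotopy, so the intersection form is zero.

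(iv)$\Rightarrow$(i). Suppose that $SH^*(W;\Q)=0$ and $d=0$. By Theorem \ref{T:ample}, $C_n\notin h\cup H^{n-2}(X;\Q)$. By the hard Lefschetz theorem, the primitive cohomology $\ker(h\cup)\subset H^n(X;\Q)$ is then non-zero, and the intersection form is non-degenerate on it. By the Lefschetz hyperplane theorem, it is the kernel of restriction to $\Sigma$. So it is the image of $H^n_c(W;\Q)\cong H_n(W;\Q)$, and the intersection form of $W$ is not zero. This contradicts (iv).

Clearly (iv)$\Rightarrow$(v). If $n$ is odd and (v) holds, then $d$ is odd by \eqref{E:key}, which gives (i).

Finally, $W$ is $d$-subcritical by Theorem \ref{T:BJ}. If it is $j$-subcritical for some $j\ge1$, then (iv) holds, and $H^{n-d}(W;\Q)\neq0$ by \eqref{E:key}. Hence $n-d\le n-j$, i.e.\ $j\le d$.
\end{proof}

\begin{corollary}
Suppose that $n$ is odd and that $X^\vee$ is a hypersurface. Then $W$ is not flexible, and the prequantization bundle $Y$ over $\Sigma$ is orderable.
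\end{corollary}

\begin{proof}
By Theorem \ref{T:main}, $SH^*(W;\Z/2)\ne0$. Flexible Weinstein manifolds have vanishing symplectic homology \cite{MS18}. A contact manifold is orderable if it has a Liouville filling with non-zero symplectic homology \cite{AM18,CCD19}.
\end{proof}

\section{Examples}\label{S:examples}

The criterion of Theorem \ref{T:ample} involves only the cohomology ring of $X$ and the class $C$, so it is often easy to evaluate.

\begin{example}\label{X:scroll}
Let $M$ be a projective manifold of dimension $m\ge 1$ with no rational curves. Let $X\to M$ be a $\CP^r$-bundle with $r\ge m$, embedded so that its fibres are linear. All lines lie in fibres, so $C$ is the class of a fibre. A general hyperplane contains no fibre. So $W\to M$ is a bundle of affine spaces, and $C|_W$ is the pull-back of the point class. Hence $SH^*(W;\K)=0$ for every $\K$, and $\df(X)=r-m$. Taking $r=m$ shows that (v) does not imply (i) in any even dimension.
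\end{example}

\begin{example}
For the Segre embedding of $\CP^m\times\CP^m$, we have $W=T^*\CP^m$. If $x$ and $y$ are the two hyperplane classes, then $h=x+y$ and $C=x^m+y^m$. Modulo $h$, this is $(1+(-1)^m)x^m$. So $SH^*(T^*\CP^m;\K)=0$ exactly when $m$ is even and $\operatorname{char}\K\neq2$. For $m=2$ this recovers an observation of Seidel \cite{Sei10}.
\end{example}

\begin{example}
Let $X=\Gr(r,m)$ in its Pl\"ucker embedding, with $2\le r\le m-r$. Then $h=\sigma_1$, and $C$ is the Schubert class of the $(r-1)\times(m-r-1)$ rectangle. Its degree is at most $n=r(m-r)$ exactly when $(r-2)(m-r-2)\le2$. This leaves three cases, which we settle with Pieri's rule.
\begin{itemize}
\item For $\Gr(2,m)$, we have $C=\sigma_{m-3}$. Modulo $h$, the class $\sigma_i$ is $0$ for odd $i$ and is $(-\sigma_{11})^{i/2}$ for even $i$. The ring $H^*(X)/(h)$ is $\K[\sigma_{11}]/(\sigma_{m-1},\sigma_m)$. So $C\notin(h)$ exactly when $m$ is odd.
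\item For $\Gr(3,6)$, we have $C=\sigma_{22}=h\cup(\sigma_{21}-\sigma_3-\sigma_{111})$.
\item For $\Gr(3,7)$, the quotient $H^{12}(X)/(h\cup H^{10}(X))$ is one-dimensional and is spanned by $\sigma_{321}$. In it, $\sigma_{42}=-\sigma_{411}=\sigma_{321}$, and $C=\sigma_{33}=-\sigma_{42}-\sigma_{321}=-2\sigma_{321}$.
\end{itemize}
Thus $SH^*(W;\K)=0$ precisely for $\Gr(2,m)$ with $m$ odd, and for $\Gr(3,7)$ when $\operatorname{char}\K\ne2$.
\end{example}

\begin{remark}
Two questions remain open. We have not determined whether the complements in Example \ref{X:scroll} with $r=m\ge 3$ are flexible. Also, if $\Sigma$ is ample but not very ample, Theorem \ref{T:ample} shows that a subcritical $W$ has $C_j|_W\ne0$ for some $j<n$, over every field. We do not know whether this condition is sufficient.
\end{remark}

\end{document}
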